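\documentclass[fleqn,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Sphalerons in the Weinberg--Salam model at an arbitrary mixing angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study static solutions of finite energy of the Weinberg--Salam equations in $\R^3$. The best known one is the sphaleron of Klinkhamer and Manton. Its existence is classical when the weak mixing angle is zero. At a positive angle, and in particular at the physical one, spherical symmetry is lost and the solution has been known through numerical and formal computations. We prove that it exists for every mixing angle in $(0,\pi/2)$ and every positive Higgs mass. More generally, we obtain a solution for each pair of positive azimuthal and polar winding numbers, which covers the classes of multisphalerons, sphaleron--antisphaleron chains and vortex rings. Each solution is a saddle point with nonzero magnetic moment, and its Higgs field vanishes on finitely many points and circles. The solutions minimize the energy under an axial and a mirror symmetry. The main obstacle is that a minimizing sequence may break apart along the axis. We exclude this by showing that all fragments carry magnetic moments of the same sign, and so attract each other.
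\end{abstract}

\section{Introduction}

Defects in gauge theories are of interest both to particle physics and to the calculus of variations. Vortices and monopoles are protected by topology, and their mathematical theory is well developed \cite{JT}. The Weinberg--Salam model of the electroweak interactions has no such protected objects of finite energy. Its static solutions are expected to be saddle points, called sphalerons. They govern the rate at which baryon number is violated at high temperature, and for this reason play a central part in electroweak baryogenesis.

Manton \cite{Manton} predicted such a saddle point in 1983 from the topology of the configuration space. Klinkhamer and Manton \cite{KM} identified it in the limit of zero mixing angle, where the hypercharge field decouples. In that limit the solution is spherically symmetric, and its existence is a problem about ordinary differential equations \cite{DHN,Burzlaff}. They argued that it should persist at positive mixing angle as an axially symmetric solution with a magnetic dipole moment. This has been confirmed numerically \cite{KKB1,KKB2}, and many further axially symmetric solutions have since been computed. To our knowledge, the existence of none of them has been proved at any positive mixing angle.

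\subsection{Main results}

Our purpose is to construct these solutions for all positive values of the coupling constants. We follow the strategy by which Alama, Bronsard, Golovaty and Lamy \cite{ABGL} obtained the Saturn ring defect in a nematic liquid crystal. A critical point that is out of reach of unconstrained minimization is found by minimizing among fields that are invariant under rotations about an axis and under reflections. The constraint forces a defect to be present. Further information comes from applying a symmetry to only a part of the minimizer: the energy does not change, but analyticity is destroyed.

We first describe the functional. A configuration consists of a $\mathfrak u(2)$-valued one-form $A$ on $\R^3$, which contains the weak isospin and hypercharge fields, and of a Higgs field $\Phi\colon\R^3\to\C^2$. We write $F_A=dA+A\wedge A$ and $D_A\Phi=d\Phi+A\Phi$. In units where $|\Phi|=1$ in the vacuum, the energy is
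\begin{equation}\label{eq:E}
E(A,\Phi)=\int_{\R^3}\Big(|F_A|^2+|D_A\Phi|^2+\lambda(1-|\Phi|^2)^2\Big)\,dx .
\end{equation}
The gauge couplings $g,g'$ enter through the invariant norm on $\mathfrak u(2)$,
\begin{equation*}
\Big|\,i\Big(x_0I+\sum_{k=1}^3x_k\tau_k\Big)\Big|^2=\beta x_0^2+\alpha\sum_{k=1}^3x_k^2,
\qquad \alpha=\frac 2{g^2},\quad \beta=\frac 2{g'^2},
\end{equation*}
where $\tau_k$ are the Pauli matrices. The mixing angle is $\arctan(g'/g)$. Critical points of $E$ are static solutions of the bosonic Weinberg--Salam equations with no electric field, and we refer to them simply as solutions.

Let $(\rho,\theta,z)$ be cylindrical coordinates, $r=(\rho^2+z^2)^{1/2}$, and let $H=\{(\rho,z)\colon\rho>0\}$ be the meridian half-plane. We consider quadruples $u=(a,\chi,y,\phi)$ on $H$, where $a$ is a real one-form, $y$ is a real function, and $\chi,\phi$ are complex functions. Away from the axis, such a quadruple defines the configuration
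\begin{equation}\label{eq:ansatz}
\Phi=\begin{pmatrix}\Re\phi\\ \Im\phi\end{pmatrix},\qquad
A=\begin{pmatrix}0&1\\-1&0\end{pmatrix}a
+i\begin{pmatrix}y+\Re\chi&\Im\chi\\ \Im\chi&y-\Re\chi\end{pmatrix}d\theta ,
\end{equation}
and we set $\cE(u)=E(A,\Phi)/2\pi$. We fix an integer $n\geq1$, the azimuthal winding number, put $\nu=n/2$, and define
\begin{equation*}
\cH=\Big\{u\in H^1_{loc}(H)\colon \cE(u)<\infty,\quad
\lim_{\rho\to0}y=\lim_{\rho\to0}|\chi|=\nu\ \text{ for a.e. }z\Big\}.
\end{equation*}
The configurations that are also symmetric across the equatorial plane form the class
\begin{equation*}
\cH_{sym}=\big\{u\in\cH\colon a_z,\,\Re\chi,\,y,\,\Re\phi\text{ are even and }
a_\rho,\,\Im\chi,\,\Im\phi\text{ are odd in }z\big\}.
\end{equation*}
Each $u\in\cH$ has an integer $\deg u$, the polar winding number. It is defined in \eqref{eq:deg} below, and equals $\frac1\pi\int_Hda$ for well-behaved fields. Let
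\begin{align*}
I(m)&=\inf\{\cE(u)\colon u\in\cH,\ \deg u=m\},\\
I_{sym}(m)&=\inf\{\cE(u)\colon u\in\cH_{sym},\ \deg u=m\}.
\end{align*}

\begin{theorem}\label{thm:main}
Let $g,g',\lambda>0$, and let $n,m\geq1$ be integers. Then $I(m)$ and $I_{sym}(m)$ are attained. Every minimizer $u$ for $I_{sym}(m)$ extends, after a change of gauge, to a smooth solution $(A,\Phi)$ on all of $\R^3$, with the following properties.
\begin{itemize}
\item[(i)] \emph{energy bounds:} there are $c,C>0$, independent of $m$, such that
\begin{equation*}
cm\leq E(A,\Phi)\leq Cm .
\end{equation*}
Moreover $I_{sym}(m)<m\,I_{sym}(1)$ for $m\geq2$.
\item[(ii)] \emph{far field:} $|D_A\Phi|$ and $1-|\Phi|$ decay exponentially, and there is $\mu>0$ such that
\begin{equation*}
y=\nu-\mu\frac{\rho^2}{r^3}+O\Big(\frac{\rho^2}{r^4}\Big)\qquad\text{as }r\to\infty .
\end{equation*}
That is, the solution has a nonzero magnetic dipole moment.
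\item[(iii)] \emph{defects:} the zero set of $\Phi$ is a nonempty finite union of points of the axis and of horizontal circles centered on the axis. It contains the origin if $m$ is odd.
\item[(iv)] \emph{instability:} the second variation of $E$ at $(A,\Phi)$ is negative in some smooth, compactly supported direction.
\end{itemize}
\end{theorem}

In particular, for every choice of positive couplings the model has infinitely many gauge inequivalent static solutions of finite energy.

\begin{remark}\label{r:names}
The case $n=m=1$ is the boundary value problem solved numerically in \cite{KKB1,KKB2} for the sphaleron. The spherical solution of \cite{KM} is an admissible competitor there, with $y\equiv\nu$. By $(ii)$ it is not a minimizer, so our solution has strictly smaller energy. For all $n$ and $m$, the value $I_{sym}(m)$ is strictly decreasing in $g'$, as one sees by using a minimizer for one value of $g'$ as a competitor for a larger value.
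\end{remark}

As in \cite{ABGL}, the symmetry turns the energy into a two-dimensional functional of Ginzburg--Landau type with weights. Here, however, there is no particle to hold the defect in place. The problem is invariant under vertical translations, and a minimizing sequence could split into fragments that share the degree and drift apart.

Excluding this is the heart of the proof. The fragments are minimizers about which nothing explicit is known, and their degrees may have either sign. We show by a maximum principle that their magnetic moments nevertheless all point the same way (Lemma~\ref{l:dipole}). All other fields decay exponentially. The fragments can therefore be joined, with their cores untouched, into a configuration of strictly lower energy (Lemma~\ref{l:binding}). This step needs $g'>0$.

The partial symmetry argument of \cite{ABGL}, which goes back to \cite{ABL}, is used twice. Changing the sign of $\Phi$ inside a surface of zeros rules out such surfaces and gives the finiteness in $(iii)$. Rotating the phase of the charged fields in the upper half-space alone gives $(iv)$.

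\subsection{Background and relevant numerical results}

The spherical solution was found by Dashen, Hasslacher and Neveu \cite{DHN}, and Burzlaff \cite{Burzlaff} proved that it exists and is unstable. The correction to its energy and its magnetic moment were computed to leading order in $g'$ in \cite{KM}. Kleihaus, Kunz and Brihaye \cite{KKB1,KKB2} solved the partial differential equations numerically over the whole range of mixing angles, with an axial ansatz of the kind introduced for monopoles in \cite{RR}. Formula \eqref{eq:ansatz} is their ansatz in a different gauge.

The other classes in Theorem~\ref{thm:main} have also been explored numerically. The case $m=1$, $n\geq2$ is that of the multisphalerons of Kleihaus and Kunz \cite{KK}, and $n=1$, $m=2$ is that of Klinkhamer's sphaleron $S^*$ \cite{Klinkhamer}. For $m\geq2$, Kleihaus, Kunz and Leissner \cite{KKL} found, at zero mixing angle, chains of zeros on the axis when $n$ is small and rings of zeros when $n$ is larger. Recent computations at the physical mixing angle are in \cite{HKMR,ZZWC}. The rigorous constructions at positive mixing angle that we know of concern objects of infinite energy in $\R^3$, such as periodic arrays of vortices and the singular Cho--Maison dyons; see \cite{Yang}.

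Using a long-range attraction to recover compactness in gauge theory is an idea of Taubes \cite{Taubes}, who applied it to a monopole and an antimonopole. The passage from strict subadditivity to compactness is that of Lions \cite{Lions}.

Some features suggested by the numerics are not proved here. We do not show that the minimizers are unique. For $n=m=1$, we do not show that the origin is the only zero, that the Morse index is exactly one, or that the energy equals the minimax value of \cite{Manton}.

The rest of the paper proceeds as follows. In Section~\ref{s:upper} we define the degree and construct admissible configurations. In Section~\ref{s:lower} we bound the energy from below and describe how a minimizing sequence may split. In Section~\ref{s:lim} we study the limits of minimizing sequences and complete the proof of Theorem~\ref{thm:main}.

\section{Upper bound}\label{s:upper}

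We begin with the energy in the meridian half-plane. Set
\begin{equation*}
b=\curl a=\partial_\rho a_z-\partial_za_\rho,\qquad D\phi=d\phi-ia\phi,\qquad D\chi=d\chi-2ia\chi .
\end{equation*}
Under the identification $\R^2=\C$, the symmetric matrix in \eqref{eq:ansatz} acts as $\phi\mapsto y\phi+\chi\bar\phi$. Substituting in \eqref{eq:E}, we find $\cE(u)=\int_He(u)\,d\rho\,dz$, where
\begin{equation}\label{eq:e}
e(u)=\alpha\rho b^2+\frac{\alpha|D\chi|^2+\beta|\nabla y|^2+|y\phi+\chi\bar\phi|^2}{\rho}
+\rho|D\phi|^2+\lambda\rho(1-|\phi|^2)^2 .
\end{equation}
This density is invariant under the gauge transformations
\begin{equation*}
u\mapsto(a+d\gamma,\,e^{2i\gamma}\chi,\,y,\,e^{i\gamma}\phi),\qquad\gamma\in H^2_{loc}(H),
\end{equation*}
which preserve $\cH_{sym}$ when $\gamma$ is odd in $z$. It is also invariant under $\phi\mapsto-\phi$ and under the conjugation $u\mapsto\bar u=(-a,\bar\chi,y,\bar\phi)$. The \emph{mirror image} $u^\sharp$ is the pullback of $\bar u$ by $z\mapsto-z$, so that $\cH_{sym}=\{u\in\cH\colon u^\sharp=u\}$.

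To define the degree we need a field whose modulus is close to one both near the axis and at infinity. Neither $\chi$ nor $\phi$ is known to have this property, so we interpolate between them. Let $\Pi$ be the nearest point projection of $\C$ onto the closed unit disc. Let $\sigma(\rho)\in[0,1]$ be smooth, equal to $1$ for $\rho\leq1$ and to $0$ for $\rho\geq2$. Set
\begin{equation*}
\psi=-\sigma\,\Pi(\chi/\nu)+(1-\sigma)\,\Pi(\phi)^2,\qquad D\psi=d\psi-2ia\psi .
\end{equation*}
Fix a smooth function $\kappa$ on $[0,1]$ with $\kappa(t)=1/t$ for $t\geq1/4$, and define
\begin{equation}\label{eq:deg}
\omega=\curl\big(\kappa(|\psi|^2)\Im(\bar\psi D\psi)+2a\big),\qquad
\deg u=\frac1{2\pi}\int_H\omega\,d\rho\,dz .
\end{equation}
With $k(t)=t\kappa(t)$, expanding the curl gives
\begin{equation}\label{eq:omega}
\omega=2k'(|\psi|^2)\Im\big(\overline{D_\rho\psi}\,D_z\psi\big)+2\big(1-k(|\psi|^2)\big)b .
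\end{equation}
Thus $\omega$ is gauge invariant and vanishes where $|\psi|\geq1/2$. We check in Section~\ref{s:lower} that the integral in \eqref{eq:deg} converges and that $\deg u\in\Z$. Conjugation and the reflection $z\mapsto-z$ each reverse the sign of $\omega$, so $\deg u^\sharp=\deg u$. Since $\omega$ is a curl, compactly supported perturbations do not change the degree.

\begin{lemma}\label{l:upper}
For every $m\in\Z$ we have $I(m)\leq I_{sym}(m)<\infty$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:upper}]
Write $\rho=r\sin\Theta$ and $z=r\cos\Theta$. Let $h(r)\in[0,1]$ be smooth, with $h=0$ for $r\leq1/2$ and $h=1$ for $r\geq1$. Define
\begin{equation}\label{eq:test}
a=m(1-h)\,d\Theta,\qquad\chi=-\nu\big(h+(1-h)e^{2im\Theta}\big),\qquad y=\nu,\qquad\phi=h .
\end{equation}
This configuration is its own mirror image, and $|\chi|=\nu$ on the axis. We compute $b=mh'/r$ and
\begin{align*}
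D\chi&=-\nu\,(1-e^{2im\Theta})\big(dh-2im\,h(1-h)\,d\Theta\big),\\
y\phi+\chi\bar\phi&=\nu\,h(1-h)(1-e^{2im\Theta}).
\end{align*}
Both expressions are $O(\rho)$ and vanish for $r\geq1$, so the energy is finite. The form $\kappa(|\psi|^2)\Im(\bar\psi D\psi)$ is also $O(\rho)$ and vanishes for $r\geq1$. Hence $\int_H\omega=2\int_Hb=2\pi m$.
\end{proof}

In a gauge where \eqref{eq:test} is regular at the origin, its Higgs field for $r\geq1$ is $(\cos m\Theta,-e^{in\theta}\sin m\Theta)$. This is the behavior at infinity prescribed in the numerical works quoted above. For $n=m=1$, and with a separate radial profile for $\phi$, \eqref{eq:test} is the ansatz of \cite{KM}.

\begin{lemma}\label{l:trunc}
Replacing $(\chi,y,\phi)$ by $(\nu\Pi(\chi/\nu),\nu\Pi(y/\nu),\Pi(\phi))$ preserves $\cH$, $\cH_{sym}$ and the degree, and does not increase the energy. Hence both infima may be taken among configurations with
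\begin{equation}\label{eq:bounds}
|\chi|\leq\nu,\qquad|y|\leq\nu,\qquad|\phi|\leq1 .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:trunc}]
The fields $a$ and $\psi$ do not change. The projection $\Pi$ is $1$-Lipschitz and commutes with rotations, so the derivative terms in \eqref{eq:e} do not increase, and neither does the potential. Where $\phi\neq0$, the quantity $|y\phi+\chi\bar\phi|$ is $|\phi|$ times the distance between the points $y$ and $-\chi\bar\phi/\phi$. Both points are projected onto the same disc, so this distance does not increase.
\end{proof}

\section{Lower bound}\label{s:lower}

In this section $\lesssim$ stands for an inequality up to a constant that depends only on $\alpha,\beta,\lambda$ and $n$. For $u\in\cH$ we put
\begin{equation*}
\hat e=e(u)+\frac{(y-\nu)^2+(|\chi|-\nu)^2}{\rho^3}.
\end{equation*}

\begin{lemma}\label{l:pointwise}
For $u\in\cH$ we have $\int_H\hat e\lesssim\cE(u)$ and
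\begin{equation}\label{eq:pointwise}
|D\psi|^2+(1-|\psi|)^2+|\omega|\lesssim\min(\rho,1/\rho)\,\hat e .
\end{equation}
In particular
\begin{equation}\label{eq:lower}
|\deg u|\lesssim\cE(u).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:pointwise}]
Hardy's inequality $\int_0^\infty v^2\rho^{-3}d\rho\leq\int_0^\infty(v')^2\rho^{-1}d\rho$ holds when $v(0)=0$. We apply it to $y-\nu$ and $|\chi|-\nu$ and use $|\nabla|\chi||\leq|D\chi|$. This gives the first claim.

By \eqref{eq:omega} we have $|\omega|\lesssim|D\psi|^2+|b|(1-|\psi|)$. For $\rho\leq1$, estimate \eqref{eq:pointwise} follows from
\begin{equation*}
|D\psi|^2\lesssim\rho\,\hat e,\qquad(1-|\psi|)^2\lesssim\rho^3\hat e,\qquad b^2\lesssim\hat e/\rho .
\end{equation*}
For $\rho\geq2$ these three quantities are all $\lesssim\hat e/\rho$. For $1\leq\rho\leq2$ we need in addition that the two fields being interpolated are close, namely
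\begin{equation*}
|\Pi(\chi/\nu)+\Pi(\phi)^2|\lesssim|y\phi+\chi\bar\phi|+|y-\nu|+\big|1-|\phi|^2\big| .
\end{equation*}
This is trivial if $|\phi|\leq1/2$. Otherwise it follows from $|\chi+\nu\phi/\bar\phi|\leq2|y\phi+\chi\bar\phi|+|y-\nu|$.
\end{proof}

Let $\e>0$ be a small constant. We say that the line $\{z=t\}$ is \emph{good} if $\int_0^\infty\hat e(\rho,t)\,d\rho<\e$. Here we disregard the null set of lines on which the restrictions of the fields are not in $H^1_{loc}$.

\begin{lemma}\label{l:integer}
If $\e$ is small enough, the integral of $\omega$ over the strip between two good lines belongs to $2\pi\Z$. Moreover $\deg u\in\Z$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:integer}]
By \eqref{eq:pointwise} and the one-dimensional Sobolev inequality, $|\psi|>1/2$ on every good line. By Fubini's theorem the same holds on some vertical lines with $\rho$ arbitrarily small, and on some with $\rho$ arbitrarily large. Let $R$ be a rectangle bounded by four such lines. We have
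\begin{equation*}
\omega=\curl\big(\kappa(|\psi|^2)\Im(\bar\psi\,d\psi)\big)+2\curl\big((1-k(|\psi|^2))a\big).
\end{equation*}
On $\partial R$, the first form is the differential of the phase of $\psi$ and the second form vanishes. Therefore
\begin{equation}\label{eq:winding}
\int_R\omega=2\pi\deg(\psi/|\psi|,\partial R).
\end{equation}
As $\omega$ is integrable, we conclude by exhausting the strip, or $H$, with such rectangles.
\end{proof}

We next fix a gauge. Let $\xi$ be the solution of $\Delta\xi=b$ given by the Dirichlet Green function $G$ of $H$. For $x$ in a compact set $K\subset H$ and $x'=(\rho',z')$ outside a neighborhood of $K$, we have $|G(x,x')|\leq C_K\,\rho'/(1+|x'|^2)$. The Cauchy--Schwarz inequality and interior elliptic estimates then show that $\xi$ is well defined and that
\begin{equation}\label{eq:coulomb}
\|\xi\|_{H^2(K)}^2\leq C_K\int_H\rho\,b^2 .
\end{equation}
Since $H$ is simply connected, a gauge transformation brings $a$ to $(-\partial_z\xi,\partial_\rho\xi)$. We call this the Coulomb gauge. If $u\in\cH_{sym}$, then $\xi$ is even in $z$ and the gauge function can be taken odd.

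\begin{lemma}\label{l:compact}
Let $u_j\in\cH$ be in the Coulomb gauge, satisfy \eqref{eq:bounds}, and have bounded energy. Then a subsequence converges weakly in $H^1_{loc}(H)$ to some $u\in\cH$. For all $L>0$ and $\eta\in C_c^\infty(\R)$,
\begin{equation*}
\int_{\{|z|<L\}}e(u)\leq\liminf_j\int_{\{|z|<L\}}e(u_j),\qquad
\int_H\eta(z)\,\omega(u_j)\longrightarrow\int_H\eta(z)\,\omega(u).
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:compact}]
By \eqref{eq:bounds} and \eqref{eq:coulomb} the sequence is bounded in $H^1_{loc}(H)$. We extract a subsequence that converges weakly there, strongly in $L^4_{loc}$, and almost everywhere. Lower semicontinuity follows. By Fatou's lemma $\int_H\hat e(u)<\infty$, which forces $y$ and $|\chi|$ to have the limit $\nu$ at the axis. So $u\in\cH$.

By \eqref{eq:deg}, $\omega(u_j)\to\omega(u)$ in the sense of distributions on $H$. By \eqref{eq:pointwise}, the integral of $|\omega(u_j)|$ over $\{\rho<\delta\}\cup\{\rho>1/\delta\}$ is $O(\delta)$ uniformly in $j$, and the same is true for $u$. This gives the last claim.
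\end{proof}

Thus no degree is lost through the axis or as $\rho\to\infty$. It can only escape in the vertical direction.

\begin{proposition}\label{p:split}
Let $m\neq0$. There are $u^1,\dots,u^q\in\cH$ of nonzero degrees, with $q\geq1$, such that
\begin{equation}\label{eq:split}
\sum_{l=1}^q\deg u^l=m,\qquad\sum_{l=1}^q\cE(u^l)\leq I(m).
\end{equation}
There are also $v^0\in\cH_{sym}$, and $v^1,\dots,v^{q'}\in\cH$ of nonzero degrees, with $q'\geq0$, such that
\begin{equation}\label{eq:splitsym}
\deg v^0+2\sum_{l=1}^{q'}\deg v^l=m,\qquad\cE(v^0)+2\sum_{l=1}^{q'}\cE(v^l)\leq I_{sym}(m).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p:split}]
Take a minimizing sequence $u_j$ for $I(m)$ that satisfies \eqref{eq:bounds}. Call a slab $\{t<z<t+1\}$, $t\in\Z$, \emph{bad} for $u_j$ if the integral of $\hat e(u_j)$ over it is at least $\e$, and \emph{good} otherwise. A good slab contains a good line. Lowering $\e$, we may assume that $\int|\omega(u_j)|<1$ on each good slab. By Lemma~\ref{l:integer}, the integral of $\omega(u_j)$ between good lines that lie in adjacent good slabs is then zero.

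The number of bad slabs is bounded. Along a subsequence they fall into finitely many clusters, lying within a fixed distance $L_0$ of integers $z_j^l$ whose mutual distances tend to infinity. Let $2\pi m_l$ be the integral of $\omega(u_j)$ between good lines that enclose the $l$-th cluster and no other. By the previous paragraph, the integer $m_l$ does not depend on the good slabs in which these lines are chosen, and $\sum m_l=m$. It is bounded, so we may assume that it does not depend on $j$.

Translate $u_j$ by $-z_j^l$, pass to the Coulomb gauge, and let $u^l$ be the limit given by Lemma~\ref{l:compact}. The clusters move apart, so $\sum\cE(u^l)\leq I(m)$. For an integer $L>L_0+1$, let $\eta_L(z)\in[0,1]$ be a smooth cutoff, equal to $1$ on $[-L,L]$ and supported in $[-L-1,L+1]$. For large $j$ its two transition slabs are good for the translated configuration. Passing to the limit, we obtain
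\begin{equation*}
\Big|\int_H\eta_L\,\omega(u^l)-2\pi m_l\Big|\leq2 .
\end{equation*}
Letting $L\to\infty$ gives $\deg u^l=m_l$, since both are integers. Discarding the limits of degree zero yields \eqref{eq:split}.

For $I_{sym}(m)$, the set of bad slabs is symmetric. At most one cluster stays at a bounded distance from $\{z=0\}$. For it we take $z_j^l=0$ and obtain $v^0\in\cH_{sym}$. If there is no such cluster, we let $v^0$ be the vacuum $(0,-\nu,\nu,1)$. The other clusters come in pairs whose limits are mirror images, with equal energies and degrees. This gives \eqref{eq:splitsym}.
\end{proof}

\section{Limit configuration}\label{s:lim}

It remains to show that only one fragment occurs in Proposition~\ref{p:split}, and to describe it. This takes several steps.
\begin{itemize}
\item In \S~\ref{ss:reg} we show that a minimizer, if there is one, is a smooth solution on $\R^3$.
\item In \S~\ref{ss:far} we find its behavior at infinity and the sign of its magnetic moment.
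\item In \S~\ref{ss:bind} we deduce that minimizers attract each other, and conclude by induction on the energy that all the infima are attained.
\item In \S~\ref{ss:zeros} and \S~\ref{ss:unstable} we use the partial symmetry argument to prove $(iii)$ and $(iv)$.
\end{itemize}
In this section a \emph{minimizer} is a configuration that attains $I(m)$ or $I_{sym}(m)$ for some $m\neq0$ and satisfies \eqref{eq:bounds}. We will see in Remark~\ref{r:bounds} that the last condition is automatic. Constants may now depend on the minimizer.

\subsection{Regularity across the axis}\label{ss:reg}

Compactly supported variations preserve the degree, so a minimizer solves the Euler--Lagrange equations of $\cE$ in $H$. For $I_{sym}$ this uses the principle of symmetric criticality \cite{Palais}. In the Coulomb gauge the equations form a semilinear elliptic system in two variables, so $u$ is smooth by the usual bootstrap, and real-analytic in $H$ by \cite{Morrey}. We record two of the equations. With $\mathcal L=\partial_\rho^2-\rho^{-1}\partial_\rho+\partial_z^2$,
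\begin{align}
\alpha\big(D_\rho^2-\rho^{-1}D_\rho+D_z^2\big)\chi&=y\phi^2+|\phi|^2\chi,\label{eq:chi}\\
\beta\,\mathcal Ly&=|\phi|^2y+\Re(\chi\bar\phi^2).\label{eq:y}
\end{align}

The fields \eqref{eq:ansatz} are exactly those that are invariant under translations of $\theta$, and under $\theta\mapsto-\theta$ combined with complex conjugation. These are symmetries of $E$. The gradient of $E$ at such a field is therefore again of the form \eqref{eq:ansatz}. It follows that a minimizer solves the full equations away from the axis.

We use the following standard consequence of Uhlenbeck's gauge fixing theorem \cite{Uhlenbeck} and of elliptic regularity; see \cite[Chapter~V]{JT} and \cite{Morrey}.
\begin{itemize}
\item[(R)] Let $(A,\Phi)\in H^1_{loc}$ be a weak solution on an open subset of $\R^3$, with $|\Phi|\leq1$. Near each point it is gauge equivalent to a real-analytic solution. If its energy in a unit ball is below a fixed threshold, then $F_A$, $D_A\Phi$ and each of their covariant derivatives are bounded on the concentric ball of radius $1/2$, by constants that depend only on the couplings and on the order of the derivative.
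\end{itemize}

\begin{lemma}\label{l:reg}
A minimizer extends, after a change of gauge, to a smooth solution on $\R^3$, and $|\Phi|^2$ is real-analytic. The fields $F_A$, $D_A\Phi$ and their covariant derivatives are bounded, and
\begin{equation}\label{eq:tozero}
|F_A|+|D_A\Phi|+(1-|\Phi|)\longrightarrow0\qquad\text{as }r\to\infty .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:reg}]
We first show that $\chi$ does not vanish near the axis. Consider a disc of radius $\delta/2$ centered at $(\delta,z_0)$, with $\delta\leq1$, and dilate it by $1/\delta$. After this rescaling, the squared $L^2$ norms of $b$, $D\chi$ and $|\chi|-\nu$ are $O(\delta)$, by Lemma~\ref{l:pointwise}. In a local Coulomb gauge the rescaled $a$ is bounded in $H^1$, hence in every $L^q$ with $q<\infty$. The right-hand side of \eqref{eq:chi} is bounded. Two applications of the interior $L^q$ estimates therefore bound $\chi$ in $W^{2,4}$, and so in $C^1$, on a smaller disc. Scaling back, we obtain
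\begin{equation*}
|\nabla|\chi||\leq C/\rho\quad\text{for }\rho\leq1,\qquad
|\chi|\to\nu\quad\text{as }\rho\to0,\text{ uniformly in }z .
\end{equation*}

On a strip $\{\rho<2\rho_0\}$ we thus have $|\chi|\geq\nu/2$, and we choose there the gauge $\chi=-|\chi|$. Then $\nu|a|\leq|D\chi|$, so $|a|^2/\rho$ is integrable on the strip. Put $X=\chi^2a$. The imaginary part of \eqref{eq:chi} reads
\begin{equation*}
-2\alpha\big(\dv X-X_\rho/\rho\big)=y\chi\Im(\phi^2).
\end{equation*}
Hence $|\dv X|+|\curl X|\leq C(1+|b|+|a|/\rho)$. We apply the interior div--curl estimate on discs of radius comparable to their distance from the axis, and sum over a covering with bounded overlap. For every $L>0$ this gives
\begin{equation}\label{eq:aH1}
\int_{\{\rho<\rho_0,\,|z|<L\}}\Big(|\nabla a|^2+\frac{|a|^2}{\rho^2}\Big)\rho\,d\rho\,dz<\infty .
\end{equation}

Now apply to \eqref{eq:ansatz} the gauge transformation $\diag(1,e^{in\theta})$. The connection becomes
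\begin{equation*}
\begin{pmatrix}0&e^{-in\theta}\\-e^{in\theta}&0\end{pmatrix}a
+i\diag\big(y-|\chi|,\ y+|\chi|-n\big)\,d\theta .
\end{equation*}
By \eqref{eq:aH1} and the integrability of $\hat e$, its Cartesian components are in $H^1_{loc}$ on the solid cylinder $\{\rho<\rho_0\}$. The new Higgs field is bounded and has square integrable covariant derivative, so it is in $H^1_{loc}$ as well. A line in $\R^3$ has zero capacity, so test fields that vanish near the axis are dense in $H^1$. The equations therefore hold weakly across the axis.

By (R) the solution is smooth in local gauges, whose transition functions are then smooth. Every bundle over $\R^3$ is trivial, so there is a global smooth gauge. The remaining claims follow from (R) and the finiteness of the energy.
\end{proof}

\subsection{The far field}\label{ss:far}

By \eqref{eq:tozero}, $\phi$ does not vanish for large $r$. This part of $H$ is simply connected, so we may choose a gauge on $H$ in which $\phi=f>0$ for $r\geq R_0$. If $u\in\cH_{sym}$, this can be done within $\cH_{sym}$, after replacing $\phi$ by $-\phi$ if necessary. For $r\geq R_0$ we write
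\begin{equation*}
\chi=-(s+iw),\qquad\zeta=y-s,\qquad p=\frac{\alpha s+\beta y}{\alpha+\beta}.
\end{equation*}
In physical terms, $p$ is the electromagnetic potential, $\zeta$ is the $Z$ field, and $(a,w)$ is the $W$ field. The density \eqref{eq:e} becomes
\begin{equation}\label{eq:photon}
e(u)=(\alpha+\beta)\frac{|\nabla p|^2}{\rho}+M(u),
\end{equation}
where the contribution of the massive fields is
\begin{align*}
M(u)={}&\rho\Big(\alpha b^2+f^2|a|^2+|\nabla f|^2+\lambda(1-f^2)^2\Big)\\
&+\frac1\rho\Big(\alpha|\nabla w-2sa|^2+\frac{\alpha\beta}{\alpha+\beta}|\nabla\zeta|^2+f^2(\zeta^2+w^2)\Big)
+\frac{4\alpha}{\rho}\big(w\,a\cdot\nabla s+w^2|a|^2\big).
\end{align*}
For $R\geq R_0$, let $\eta(r)$ be equal to $1$ for $r\leq R$, equal to $0$ for $r\geq R+1$, and affine in between. We define $u_R$ by keeping $p$ and multiplying $a$, $w$, $\zeta$ and $1-f$ by $\eta$. Then $u_R=u$ for $r\leq R$, and
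\begin{equation}\label{eq:em}
u_R=(0,-p,p,1)\qquad\text{for }r\geq R+1 .
\end{equation}

\begin{lemma}\label{l:decay}
For large $R$, the configuration $u_R$ belongs to $\cH$, it is symmetric if $u$ is, and $\omega(u_R)=\omega(u)$. This function vanishes for $r\geq R$. There are $c,C>0$ such that
\begin{equation*}
\cE(u_R)\leq\cE(u)+Ce^{-cR},\qquad|D_A\Phi|+(1-|\Phi|)\leq Ce^{-cr}.
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:decay}]
We have $|D_A\Phi|^2=|\nabla f|^2+f^2|a|^2+f^2(\zeta^2+w^2)/\rho^2$. The curvature $|F_A|$ controls $|\nabla y|/\rho$ and $|\nabla s+2wa|/\rho$. So \eqref{eq:tozero} gives
\begin{equation}\label{eq:small}
|a|+|1-f|+\frac{|w|+|\zeta|+|\nabla s|+|\nabla\zeta|}{\rho}\longrightarrow0\qquad\text{as }r\to\infty .
\end{equation}
The same holds for $u_R$, uniformly in $R$. The cutoff changes $y$ and $\chi$ by $O(\rho)$, so it preserves the condition on the axis. Integrating $\partial_\rho y$ from the axis shows that $y\to\nu$ as $r\to\infty$ in $\{\rho\leq2\}$. Hence $\psi$ is close to $1$ for large $r$, both for $u$ and for $u_R$, and $\omega$ vanishes there.

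The only term of $M$ without a sign satisfies
\begin{equation*}
\frac{|w\,a\cdot\nabla s|}{\rho}\leq\frac{|\nabla s|}{\rho}\Big(\rho|a|^2+\frac{w^2}{\rho}\Big).
\end{equation*}
By \eqref{eq:small}, for large $r$ and for both $u$ and $u_R$, the density $M$ is therefore comparable to
\begin{equation*}
\rho\big(b^2+|a|^2+|\nabla f|^2+(1-f)^2\big)+\frac{|\nabla w-2sa|^2+|\nabla\zeta|^2+\zeta^2+w^2}{\rho}.
\end{equation*}
Denote by $s_R$ the function $s$ of $u_R$. Then $|s-s_R|\leq|\zeta|\leq\rho$, and
\begin{equation*}
\nabla(\eta w)-2s_R\,\eta a=\eta(\nabla w-2sa)+w\nabla\eta+2\eta(s-s_R)a .
\end{equation*}
The other terms are handled by the product rule, and we obtain $M(u_R)\leq CM(u)$ on $\{R<r<R+1\}$.

So $u_R$ is admissible, and the first term in \eqref{eq:photon} is the same for $u$ and $u_R$. Minimality yields
\begin{equation*}
\int_{\{r>R\}}M(u)\leq\int_{\{r>R\}}M(u_R)\leq C\int_{\{R<r<R+1\}}M(u).
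\end{equation*}
The left-hand side thus decreases by the factor $1-1/C$ when $R$ increases by one. It decays exponentially, and the bound on $\cE(u_R)$ follows. The pointwise bound follows because $|D_A\Phi|$ and $|\Phi|$ are Lipschitz on $\R^3$.
\end{proof}

The next lemma is the key point: the sign of the magnetic moment does not depend on the degree.

\begin{lemma}\label{l:dipole}
For every minimizer there is $\mu>0$ such that, as $r\to\infty$,
\begin{equation}\label{eq:dipole}
\nu-y=\mu\frac{\rho^2}{r^3}+O\Big(\frac{\rho^2}{r^4}\Big),\qquad
\nu-p=\mu\frac{\rho^2}{r^3}+O\Big(\frac{\rho^2}{r^4}\Big).
\end{equation}
Moreover $\max(|y|,|\chi|)<\nu$ in $H$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:dipole}]
We first prove \eqref{eq:dipole} for some $\mu\in\R$. The current
\begin{equation*}
J=\Im(\Phi^\dagger D_A\Phi)=\big(|\phi|^2y+\Re(\chi\bar\phi^2)\big)\,d\theta
\end{equation*}
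is a smooth one-form on $\R^3$ with bounded derivatives. By Lemma~\ref{l:decay} and interpolation, $J$ and $\nabla J$ decay exponentially.

Set $Y=(\nu-y)\,d\theta$. By Lemma~\ref{l:pointwise}, $\nabla Y$ and $Y/r$ are in $L^2(\R^3)$. Equation \eqref{eq:y} says that $-\beta\Delta Y=J$ away from the axis, and hence on $\R^3$. So $Y$ is the Newtonian potential of $J/\beta$. Since $J$ is azimuthal and invariant under rotations, its integral vanishes and its first moments are those of a vertical magnetic dipole. Expanding the Newtonian kernel, we get
\begin{equation*}
Y=\mu\frac{\rho^2}{r^3}\,d\theta+Y',\qquad|Y'|\leq Cr^{-3},\quad|\nabla Y'|\leq Cr^{-4}\quad\text{for }r\geq1 .
\end{equation*}
The form $Y'$ vanishes on the axis, so $|Y'|\leq C\rho r^{-4}$. This is the expansion of $y$. For large $r$ we have $J=f^2\zeta\,d\theta$, and $J$ also vanishes on the axis. Thus $|\zeta|\leq C\rho^2e^{-cr}$, which gives the expansion of $p$.

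We turn to the sign. Kato's inequality applied to \eqref{eq:chi} and \eqref{eq:y} gives
\begin{equation*}
\alpha\,\mathcal L|\chi|\geq|\phi|^2(|\chi|-|y|),\qquad
\beta\,\mathcal L|y|\geq|\phi|^2(|y|-|\chi|).
\end{equation*}
Each right-hand side is nonnegative where the corresponding function is the larger of the two. Another application of Kato's inequality gives $\mathcal L\max(|y|,|\chi|)\geq0$. Define
\begin{equation*}
U=\frac{\nu-\max(|y|,|\chi|)}{\rho^2}\geq0 .
\end{equation*}
We use a device familiar from the theory of vortex rings in fluids \cite{Ni}:
\begin{equation*}
\rho^{-2}\mathcal L(\rho^2U)=\partial_\rho^2U+\frac3\rho\,\partial_\rho U+\partial_z^2U
\end{equation*}
is the Laplacian of $U$, viewed as a function on $\R^4\times\R$ that is radial in the first factor. So $U$ is nonnegative and superharmonic on $\R^5$ minus a line. A line is a polar set, and $U$ extends to a superharmonic function on $\R^5$. Either $U\equiv0$, or $U>0$ everywhere. In the second case, comparison with the fundamental solution gives $U\geq cr^{-3}$ for $r\geq1$. Since $\nu-y\geq\rho^2U$, we then have $\mu\geq c>0$.

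Suppose that $U\equiv0$. On the open set $\{|\chi|<\nu\}$ we have $|y|=\nu$, and \eqref{eq:y} forces $\phi=0$ there. As $\phi$ is analytic and not identically zero, this set is empty. So $|\chi|\equiv\nu$, and \eqref{eq:chi} gives
\begin{equation*}
0=\frac\alpha2\,\mathcal L|\chi|^2=\alpha|D\chi|^2+\big(\nu^2|\phi|^2+y\Re(\bar\chi\phi^2)\big).
\end{equation*}
The bracket is nonnegative by \eqref{eq:bounds}, and it vanishes only if $\bar\chi\phi^2$ is real. In the gauge $\chi=-\nu$ we conclude that $a=0$ and that $\psi$ is real. Then $\omega=0$, contrary to $\deg u\neq0$.
\end{proof}

\begin{remark}\label{r:bounds}
Any configuration that attains $I(m)$ or $I_{sym}(m)$, $m\neq0$, satisfies \eqref{eq:bounds}. Indeed, its truncation in Lemma~\ref{l:trunc} is a minimizer, and the strict inequality in Lemma~\ref{l:dipole} shows that the truncation has not changed $\chi$ or $y$. It has not changed $\phi$ either, since otherwise the potential energy would have decreased.
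\end{remark}

\subsection{The absence of splitting}\label{ss:bind}

\begin{lemma}\label{l:binding}
Let $u^1,\dots,u^q$ be minimizers, with $q\geq2$. There is $u\in\cH$ such that
\begin{equation*}
\deg u=\sum_{l=1}^q\deg u^l,\qquad\cE(u)<\sum_{l=1}^q\cE(u^l).
\end{equation*}
If $u^{q+1-l}=(u^l)^\sharp$ for every $l$, then $u$ can be taken in $\cH_{sym}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:binding}]
Put each $u^l$ in the gauge of \S~\ref{ss:far}, respecting the relation $u^{q+1-l}=(u^l)^\sharp$ if it holds. Let $d$ be large and $R=\delta d$, where $\delta>0$ is small and fixed below. Translate $u^l$ and its cutoff $u^l_R$ to the height $z_l=(l-\frac{q+1}2)d$. Write $r_l$ for the distance to $(0,z_l)$, $B_l=\{r_l<R+1\}$, and $p_l$ for the translated function $p$.

Let $\mu_-$ and $\mu_+$ be the smallest and the largest of the moments given by Lemma~\ref{l:dipole}. On $\{R+1\leq r_l\leq R+2\}$ and for $l'\neq l$, \eqref{eq:dipole} gives
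\begin{equation*}
\nu-p_l\geq\frac{\mu_-\rho^2}{2(R+2)^3},\qquad
\nu-p_{l'}\leq\frac{2\mu_+\rho^2}{(d/2)^3}.
\end{equation*}
Since $\mu_->0$, we can fix $\delta$ so that $p_l<p_{l'}$ on this set for all large $d$. Define
\begin{equation*}
u=u^l_R\ \text{ in }B_l,\qquad
u=(0,-P,P,1)\ \text{ in }\Omega=H\setminus\bigcup_lB_l,\qquad P=\min_lp_l .
\end{equation*}
By \eqref{eq:em} the two definitions match along $\partial B_l$. In $\Omega$ we have $0\leq\nu-P\leq C\rho^2R^{-3}$. So the condition on the axis holds, and $\psi$ is close to $1$ in $\Omega$. By Lemma~\ref{l:decay}, the degree of $u$ is the sum of the degrees. The construction is symmetric when the list is.

Almost everywhere $|\nabla P|^2\leq\sum_l|\nabla p_l|^2$. By \eqref{eq:photon},
\begin{equation*}
\cE(u)\leq\sum_l\int_{B_l\cup\Omega}e(u_R^l)
\leq\sum_l\cE(u^l_R)-(\alpha+\beta)\int_{B_2}\frac{|\nabla p_1|^2}{\rho}.
\end{equation*}
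For $|z-z_2|\leq1$, the Cauchy--Schwarz inequality and \eqref{eq:dipole} give
\begin{equation*}
\int_0^1\frac{|\partial_\rho p_1(\rho,z)|^2}{\rho}\,d\rho\geq2\big(\nu-p_1(1,z)\big)^2\geq c\,d^{-6}.
\end{equation*}
Together with Lemma~\ref{l:decay}, this yields
\begin{equation*}
\cE(u)\leq\sum_l\cE(u^l)+Ce^{-c\delta d}-c\,d^{-6},
\end{equation*}
which proves the claim for large $d$.
\end{proof}

\begin{proof}[Proof of existence and of Parts (i) and (ii) of Theorem~\ref{thm:main}]
Suppose that $I(m)$ is not attained for some $m\neq0$. By \eqref{eq:lower}, only finitely many degrees occur below any given energy, so we can choose such an $m$ with $I(m)$ least. Let $u^1,\dots,u^q$ be as in \eqref{eq:split}, with degrees $m_l$. If $q=1$, then $u^1$ attains $I(m)$. So $q\geq2$, and $I(m_l)<I(m)$ for every $l$. Each $I(m_l)$ is therefore attained, and Lemma~\ref{l:binding} gives
\begin{equation*}
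I(m)<\sum_lI(m_l)\leq I(m).
\end{equation*}
This contradiction shows that $I(m)$ is attained for every $m\neq0$.

Suppose next that some $I_{sym}(m)$, $m\neq0$, is not attained, and choose $m$ with $I_{sym}(m)$ least. Let $v^0,\dots,v^{q'}$ be as in \eqref{eq:splitsym}, with degrees $m_l$. If $q'=0$, then $v^0$ attains $I_{sym}(m)$. So $q'\geq1$ and $I_{sym}(m_0)<I_{sym}(m)$. Either $m_0=0$, in which case $I_{sym}(m_0)=0$, or $I_{sym}(m_0)$ is attained. Form a symmetric list from minimizers for $I(m_1),\dots,I(m_{q'})$ and their mirror images, with a minimizer for $I_{sym}(m_0)$ in the middle if $m_0\neq0$. Lemma~\ref{l:binding} gives
\begin{equation*}
I_{sym}(m)<I_{sym}(m_0)+2\sum_{l\geq1}I(m_l)\leq I_{sym}(m),
\end{equation*}
which is again a contradiction.

Smoothness and $(ii)$ now follow from Lemmas~\ref{l:reg}, \ref{l:decay} and \ref{l:dipole}, in view of Remark~\ref{r:bounds}. The lower bound in $(i)$ is \eqref{eq:lower}. For $m\geq2$, Lemma~\ref{l:binding} applied to $m$ copies of a minimizer for $I_{sym}(1)$ gives $I_{sym}(m)<mI_{sym}(1)$, and with it the upper bound.
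\end{proof}

\subsection{The zeros of the Higgs field}\label{ss:zeros}

From now on $u$ is a minimizer for $I_{sym}(m)$.

\begin{proof}[Proof of Part (iii) of Theorem~\ref{thm:main}]
Suppose that $\Phi$ has no zero in $\R^3$. By \eqref{eq:tozero}, $|\Phi|$ is then bounded away from zero, and we may use the gauge $\phi=f>0$ on all of $H$. Since $F_A$ and $D_A\Phi$ are bounded, $|y-\nu|\leq C\rho^2$ and $|y+\chi|\leq C\rho$. So $\psi$ is close to $1$ near the axis, as well as for large $r$. By \eqref{eq:winding} the degree is zero, which is false.

Let $m$ be odd, and work in a gauge where $u^\sharp=u$. By the proofs of Lemmas~\ref{l:reg} and \ref{l:decay}, $|\psi|>1/2$ outside a compact subset of $H$. Apply \eqref{eq:winding} to a rectangle $[\rho_1,\rho_2]\times[-L,L]$ with $\rho_1$ small and $\rho_2,L$ large. As $\psi(\rho,-z)=\overline{\psi(\rho,z)}$, the phase of $\psi$ increases by $m\pi$ along the upper half of the boundary. So the real numbers $\psi(\rho_1,0)$ and $\psi(\rho_2,0)=\phi(\rho_2,0)^2$ have opposite signs. Hence $\chi(\rho,0)\to+\nu$ as $\rho\to0$. On $\{z=0\}$ we have $|y+\chi|\,|\phi|\leq\rho|D_A\Phi|$, and it follows that $\Phi(0)=0$.

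It remains to show that the set $Z$ of zeros of $\Phi$ in a plane containing the axis is finite. This set is compact, and it is the zero set of a real-analytic function that does not vanish identically. It is therefore a finite graph, and an even number of edges meet at each of its vertices \cite{Sullivan}. If $Z$ is infinite, it contains a simple closed curve. As $Z$ is symmetric about the axis, $H\setminus Z$ then has a bounded component.

Let $O$ be the union of the bounded components of $H\setminus Z$. This set is symmetric in $z$. In the Coulomb gauge, replace $\phi$ by $-\phi$ in $O$ and leave the rest of $u$ unchanged. Since $\phi=0$ on $\partial O\cap H$, the new configuration is in $\cH_{sym}$. It has the same energy and the same fields $a$ and $\psi$, so it is a minimizer, and is analytic in $H$. It agrees with $u$ for large $r$, and hence everywhere. Thus $\phi=0$ in $O$, which is absurd.
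\end{proof}

\subsection{Ruling out stability}\label{ss:unstable}

Along the equatorial plane, the mirror symmetry splits $\C^2$ into two parallel line bundles, and the Higgs field lies in the first one. We can cut the configuration along this plane and glue it back after rotating the second line bundle by a constant phase. This does not change the energy, but the result is not a solution. We use the infinitesimal form of this observation, in the manner of Courant's nodal domain argument.

\begin{proof}[Proof of Part (iv) of Theorem~\ref{thm:main}]
In the direction $V=(c,\varphi)$, the term of second order in the expansion of $E$ is
\begin{align*}
Q(V)=\int_{\R^3}\Big(&|d_Ac|^2+2\langle F_A,c\wedge c\rangle+|D_A\varphi+c\Phi|^2+2\Re\langle D_A\Phi,c\varphi\rangle\\
&+4\lambda(\Re\langle\Phi,\varphi\rangle)^2-2\lambda(1-|\Phi|^2)|\varphi|^2\Big)\,dx .
\end{align*}
We also write $Q(\cdot,\cdot)$ for the associated bilinear form. By Lemma~\ref{l:reg}, $Q$ is continuous on the space $\mathcal X$ of pairs with $c$, $d_Ac$, $\varphi$, $D_A\varphi$ in $L^2$. Smooth compactly supported pairs are dense in $\mathcal X$, by cutting off and mollifying. So it suffices to derive a contradiction from the assumption that $Q\geq0$ on $\mathcal X$.

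On $\{z=0\}$ we have $a_\rho=\Im\chi=\Im\phi=0$. In the gauge \eqref{eq:ansatz}, the tangential part of $A$ is therefore diagonal on this plane, and the second component of $\Phi$ vanishes. Hence $T=i\diag(0,1)$ satisfies
\begin{equation}\label{eq:T}
T\Phi=0,\qquad d_AT=0\ \text{ in tangential directions},
\end{equation}
on the plane minus the origin. We pass to a smooth gauge on $\R^3$. There $T$ is bounded and solves $dT=-[A,T]$ along the punctured plane, so it extends smoothly across the origin. For large $r$, $T$ equals $i$ times the orthogonal projection onto $\Phi^\perp$. We extend $T$ to a smooth $\mathfrak u(2)$-valued function on $\R^3$ that is given by this same formula outside a large ball.

Consider the infinitesimal gauge transformation
\begin{equation*}
V=(c,\varphi)=(d_AT,-T\Phi),\qquad d_Ac=[F_A,T],\qquad D_A\varphi+c\Phi=-TD_A\Phi .
\end{equation*}
For large $r$ we have $\varphi=0$ and $|c|\leq C|D_A\Phi|$, so $V\in\mathcal X$. By gauge invariance $V$ solves the linearized equations, and $Q(V,\cdot)=0$ on $\mathcal X$.

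Let $V^+$ be equal to $V$ for $z>0$ and to zero for $z<0$. By \eqref{eq:T}, $\varphi$ and the tangential part of $c$ vanish on the plane. Therefore $V^+\in\mathcal X$, and
\begin{equation*}
Q(V^+)=Q(V,V^+)=0 .
\end{equation*}
Since $Q\geq0$, it follows that $Q(V^+,V')=0$ for every smooth compactly supported $V'$. We integrate by parts in the upper half-space. The interior terms vanish because $V$ solves the linearized equations, so the boundary terms must vanish too:
\begin{equation*}
[F_A(\partial_z,\cdot),T]=0,\qquad T\,D_A\Phi(\partial_z)=0\qquad\text{on }\{z=0\}.
\end{equation*}
In terms of $u$, these conditions read
\begin{equation}\label{eq:cauchy}
b=\Im D_z\chi=\Im D_z\phi=0\qquad\text{on }\{z=0\}.
\end{equation}

Starting from the Coulomb gauge, use the odd, analytic gauge function $-\int_0^za_z$ to arrange that $a_z=0$. By the mirror symmetry and \eqref{eq:cauchy}, the functions $a_\rho$, $\Im\chi$ and $\Im\phi$ vanish on $\{z=0\}$ together with their first derivatives in $z$. So the analytic solutions $u$ and $\bar u$ have the same Cauchy data on this line. In this gauge the Euler--Lagrange equations for $a_\rho,\chi,y,\phi$ give their second derivatives in $z$ in terms of derivatives of lower order in $z$. Thus $u$ and $\bar u$ have the same Taylor series, and $u=\bar u$ in $H$. This means that $a=0$ and that $\psi$ is real, so $\deg u=0$. The contradiction proves $(iv)$ and completes the proof of Theorem~\ref{thm:main}.
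\end{proof}

\end{document}
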